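\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath, amssymb, hyperref}

\title[Profiniteness of volume in type $A_1$]{Profiniteness of volume and the congruence subgroup property in type $A_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40, 20E18, 20H05, 11N36}
\keywords{profinite rigidity, volume, congruence subgroup problem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sel}{Sel}
\newcommand{\G}{\mathbf{G}}
\newcommand{\hG}{\widehat{\mathbf{G}}}
\newcommand{\hGam}{\widehat{\Gamma}}
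\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We prove unconditionally that profinitely isomorphic irreducible lattices in a product of at least two groups $\SL_2$ over local fields of characteristic zero have equal covolume. For uniform lattices, Kammeyer, Kionke and K\"ohl had obtained this assuming the congruence subgroup property. We remove the assumption by proving the higher rank case of Serre's congruence subgroup conjecture for all quaternion algebras over number fields.
\end{abstract}

\maketitle

\section{Introduction}

The finite quotients of a finitely generated group $\Gamma$ are encoded in its profinite completion $\hGam$. If $\Gamma$ is a lattice in a Lie group, one would like to know how much of its geometry can be read off from $\hGam$. Volume is the first invariant to test.

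\begin{question}\label{q:volume}
Do two irreducible lattices in a semisimple Lie group have the same covolume whenever their profinite completions are isomorphic?
\end{question}

For hyperbolic $3$-manifolds this is a problem from Reid's list \cite[Question~7.4]{Reid}, and a positive answer follows from a recent preprint of Xu~\cite{Xu}. In higher rank, Kammeyer, Kionke and K\"ohl \cite{KKK} gave a positive answer for lattices with a strong form of the congruence subgroup property, which they call CSP*. This covers all non-uniform lattices. It leaves open the uniform lattices in the simplest groups of higher rank, those acting on products of hyperbolic planes and hyperbolic $3$-spaces. We settle this case.

\begin{theorem}\label{thm:real}
Let $G$ be a connected Lie group with finite center which is locally isomorphic to $\SL_2(\mathbb{R})^a \times \SL_2(\mathbb{C})^b$ with $a+b \ge 2$, and let $\mu$ be a Haar measure on $G$. If $\Gamma, \Delta \le G$ are residually finite irreducible lattices with $\hGam \cong \widehat{\Delta}$, then $\mu(G/\Gamma) = \mu(G/\Delta)$.
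\end{theorem}

Residual finiteness is automatic if $G$ is linear. The lattices in question come from quaternion algebras, and our main task is to solve the congruence subgroup problem for them.

\begin{theorem}\label{thm:csp}
Let $D$ be a quaternion algebra over a number field $k$ and let $\G = \mathbf{SL}_1(D)$. Let $S$ be a finite set of places containing the infinite ones. Assume that $D$ splits at all finite places in $S$ and at no fewer than two places in $S$. Then the congruence kernel $C(\G,S)$ is central and finite. It is isomorphic to the group $\mu(k)$ of roots of unity in $k$ if $S$ contains no finite place and $D$ ramifies at every real place. Otherwise it is trivial.
\end{theorem}

For $D = M_2(k)$ this is due to Serre \cite{Serre}, who conjectured finiteness of the congruence kernel for all simply-connected simple groups of higher $S$-rank. For division algebras, the closest earlier results concern infinite sets $S$. Prasad and Rapinchuk treated cofinite sets \cite{PR96} and generalized arithmetic progressions \cite{PR16}, Radhika and Raghunathan refined the latter result \cite{RR}, and Rapinchuk recently reached all sets of positive Dirichlet density \cite{Rap}. As recorded in \cite[Section~1]{Rap}, the case of finite $S$ had remained open even for quaternion algebras.

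\medskip
As in \cite{KKK}, we may also allow $\fp$-adic factors and two different ambient groups. In the terminology of that article, an \emph{algebraically simply-connected semisimple Lie group} is a finite product of groups $\G_i(k_i)$, where $k_i$ is a local field of characteristic zero and $\G_i$ is simply-connected and absolutely almost simple. Its \emph{renormalized Killing measure} \cite[Definition~1.6]{KKK} is the product of the Haar measures given by the Killing forms, with two adjustments. Each archimedean factor is divided by the volume of its compact real form. The result is doubled if all factors are archimedean and one of them is not topologically simply-connected.

\begin{theorem}\label{thm:general}
Let $G = \SL_2(k_1) \times \dots \times \SL_2(k_r)$, where $r \ge 2$ and the $k_i$ are local fields of characteristic zero. Let $H$ be any algebraically simply-connected semisimple Lie group of rank at least two without compact factors. If irreducible lattices $\Gamma \le G$ and $\Delta \le H$ satisfy $\hGam \cong \widehat{\Delta}$, then they have the same renormalized Killing covolume.
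\end{theorem}

Thus CSP* can be deleted from \cite[Theorems~1.2 and~1.7]{KKK} in type $A_1$. We do not remove it for the remaining uniform lattices, which have type $A_n$ with $n \ge 2$, $D_4$ or $E_6$.

\medskip
The proof of Theorem~\ref{thm:csp} compares two descriptions of the centralizer of a random element $x$ of an $S$-arithmetic group, where $x$ is conditioned to be close to $1$ at some auxiliary primes. If the congruence kernel is not central, a non-congruence quotient has many independent Hecke translates. The images of $x$ in these quotients form a random pattern, which every element commuting with $x$ must preserve. This forces the centralizer to be congruent to $\pm 1$ at the auxiliary primes. On the other hand, in higher rank the centralizer contains a unit of the quadratic field $k(x)$ that is independent of $x$. We cannot write this unit down, but it defines a class in a $2$-Selmer group, and a sieve shows that such a class is rarely trivial at many auxiliary primes.

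Several ingredients are borrowed. Deducing centrality from information on centralizers in the arithmetic completion is the strategy of \cite{Serre, PR16, Rap}. The Selmer groups come from the genus theory of Gauss and R\'edei, viewed as descent on Pell conics \cite{Lem}. Averages of such groups were studied in other families in \cite{HB, FK}, and sieving for soluble conics goes back to \cite{Serre90}. Poonen and Stoll \cite{PS} used the local distribution of Selmer classes to control unknown generators. Counting lattice elements by mixing is a method of Margulis, see \cite{EM}.

Section~\ref{sec:known} collects the results we quote. Section~\ref{sec:centralizers} contains the group theory and Section~\ref{sec:sieve} the sieve. They are combined in Section~\ref{sec:proof}, which closes with an example.

\section{Background on congruence kernels}\label{sec:known}

Let $k$, $D$, $\G$ and $S$ be as in Theorem~\ref{thm:csp}. In view of \cite{Serre}, we assume that $D$ is a division algebra. We put $n = [k:\mathbb{Q}]$. A finite place $v$ is identified with its prime ideal $\fp = \fp_v$, of norm $q_v = \N\fp$. We write $\A$ for the adeles of $k$ and $\A_S$ for the adeles without the components in $S$. The set $\mathcal{A}$ of finite places at which $D$ ramifies is disjoint from $S$.

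Fix a maximal order $\mathcal{D} \subset D$ and let $K_v$ be the norm one group of $\mathcal{D}_v$. For finite $v \notin \mathcal{A}$ we identify $\mathcal{D}_v = M_2(\OO_v)$. Until Theorem~\ref{thm:csp} is proven, we put
\[ K = \prod_{v \notin S} K_v, \qquad \Gamma = \G(k) \cap K. \]
Let $\hG$ be the completion of $\G(k)$ in the topology defined by the finite index subgroups of $\Gamma$. Strong approximation gives an exact sequence of locally compact groups
\[ 1 \longrightarrow C \longrightarrow \hG \overset{\pi}{\longrightarrow} \G(\A_S) \longrightarrow 1, \]
in which $C = C(\G,S)$ is profinite and $\pi^{-1}(K) = \hGam$. For $x \in \hG$, we write $x_v$ for the $v$-component of $\pi(x)$. We put
\[ C_1 = \overline{[C,\hG]}, \]
so that $C$ is central if and only if $C_1 = 1$. The \emph{metaplectic kernel} $M(\G,S)$ is the kernel of the restriction from the measurable cohomology $H^2(\G(\A_S), \mathbb{R}/\mathbb{Z})$ to $H^2(\G(k), \mathbb{R}/\mathbb{Z})$.

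\begin{theorem}[Margulis, Prasad--Rapinchuk]\label{thm:known}\
\begin{enumerate}
\item The group $M(\G,S)$ is isomorphic to $\mu(k)$ if $S$ contains no finite place and $D$ ramifies at every real place. Otherwise it is trivial.
\item The group $C/C_1$ is finite. If $C_1 = 1$, then $C$ is dual to $M(\G,S)$.
\item Let $V_0 \supseteq \mathcal{A}$ be a nonempty finite set of finite places. Then the profinite completion of $\G(k) \cap \prod_{v \in V_0} K_v$ is $\prod_{v \in V_0} K_v$.
\end{enumerate}
\end{theorem}

Part~(1) is the main theorem of \cite{PR96} in the form of \cite[Theorem~2.2]{KKK}. For~(2) see \cite[Theorem~2]{PRsurvey} and its proof: the inflation-restriction sequence embeds the dual of $C/C_1$ into $M(\G,S)$. Part~(3) is the triviality of the congruence kernel for a cofinite set of places \cite{PR96}, and is also contained in \cite[Theorem~1.1]{Rap}. Parts (2) and (3) use the Margulis--Platonov conjecture, which for quaternion algebras is a theorem of Margulis \cite[Chapter~9]{PlRa}. We do not need the recent preprint \cite{OpenAI} on the general case of that conjecture.

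An irreducible higher rank lattice has CSP* if its congruence kernel is finite and has the same order as the metaplectic kernel, and if a further condition holds which concerns only outer forms of type $A_n$ \cite[Definition~2.3]{KKK}. The last condition is empty in type $A_1$.

\begin{theorem}[{\cite[Theorems~1.2 and~1.7]{KKK}}]\label{thm:kkk}
Let $\Lambda_1 \le G_1$ and $\Lambda_2 \le G_2$ be profinitely isomorphic, residually finite, irreducible lattices with CSP*, where $G_1$ and $G_2$ have rank at least two and no compact factors.
\begin{enumerate}
\item If $G_1 = G_2$ is a connected semisimple Lie group with finite center, then the covolumes agree for any Haar measure.
\item If $G_1$ and $G_2$ are algebraically simply-connected semisimple Lie groups, then the renormalized Killing covolumes agree.
\end{enumerate}
\end{theorem}

We have made residual finiteness explicit because the proof of (1) in \cite{KKK} passes to finite index subgroups that avoid the center.

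\section{Centralizers in the arithmetic completion}\label{sec:centralizers}

We first show that a finite quotient of $C_1$ is moved at infinitely many places.

\begin{lemma}\label{lem:places}
Let $N$ be a proper open normal subgroup of $C_1$ and let $\mathcal{N}$ be its normalizer in $\hG$. Then $\G(k_v) \not\subseteq \pi(\mathcal{N})$ for infinitely many $v \notin S$.
\end{lemma}

\begin{proof}
The group $\mathcal{N}$ is open and contains $C_1$. If the assertion fails, then $\pi(\mathcal{N})$ contains $J = \G(\A_{S \cup V_0})$ for some nonempty finite set $V_0 \supseteq \mathcal{A}$ disjoint from $S$. Put $R = \pi^{-1}(J)$.

Let $R_0$ be the intersection of all open finite index subgroups of $R$. It is closed and normal in $\hG$, and we claim that $R_0 = R$. The groups $\SL_2(k_v)$ have no proper finite index subgroups, so every open finite index subgroup of $R$ maps onto $J$. As $C$ is compact, $R_0$ also maps onto $J$. Hence $\hG/R_0$ is an extension of $\prod_{v \in V_0}\G(k_v)$ by the profinite group $R/R_0$. The preimage $E_0$ of $\prod_{v \in V_0} K_v$ in this extension is open and profinite, and $\Gamma_0 = \G(k) \cap \prod_{v \in V_0} K_v$ is dense in it. We obtain surjections
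\[ \widehat{\Gamma_0} \longrightarrow E_0 \longrightarrow \prod_{v \in V_0} K_v \]
whose composition is injective by Theorem~\ref{thm:known}(3). This proves the claim.

The open subgroup $\mathcal{N} \cap R$ maps onto $J$ and contains $C_1$, so it has finite index in $R$ and therefore equals $R$. By the claim again, $R$ acts trivially on the finite group $C/N$. Thus the normal subgroup $C_2 = \overline{[C,R]}$ of $\hG$ lies in $N$. If $\pi(g) \in \prod_{v \in V_0}\G(k_v)$, then $r \mapsto [g,r]C_2$ is a continuous homomorphism from $R$ to the profinite group $C/C_2$, hence trivial. Such elements $g$ generate $\hG$ together with $R$, and $C \subseteq R$. So $C/C_2$ is central in $\hG/C_2$, which gives the contradiction $C_1 \subseteq C_2 \subseteq N$.
\end{proof}

Let $v$ be a finite place of odd residue characteristic with a fixed uniformizer $\varpi$. For $j \ge 1$ we define
\begin{align*}
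B_v(j) &= 2 - \varpi^{2j} + \varpi^{2j+1}\OO_v,\\
\Omega_v(j) &= \{ x \in \SL_2(\OO_v) : x \equiv 1 \bmod \varpi^j,\ \tr x \in B_v(j) \}.
\end{align*}
For $t \in B_v(j)$, both $2+t$ and $2-t$ are nonzero squares in $k_v$. The set $\Omega_v(j)$ is compact, open and invariant under conjugation by $\GL_2(\OO_v)$. Its elements of trace $t$ are exactly the matrices
\begin{equation}\label{eq:shape}
x = \tfrac{t}{2} + \sqrt{1 - t^2/4}\; y, \qquad y \in M_2(\OO_v),\quad \tr y = 0,\quad \det y = 1,
\end{equation}
where the square root has valuation $j$. Such a matrix $y$ is not scalar modulo $\varpi$, so it is $\GL_2(\OO_v)$-conjugate to $w = \left(\begin{smallmatrix} 0 & -1 \\ 1 & 0 \end{smallmatrix}\right)$. It is even $\SL_2(\OO_v)$-conjugate to $w$, because $\det \colon \OO_v[w]^\times \to \OO_v^\times$ is onto. In particular, $k_v[x] \cap M_2(\OO_v) = \OO_v[y]$ is the maximal order of $k_v[x]$.

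\begin{proposition}\label{prop:centralizer}
Suppose $C_1 \ne 1$. Then there are an open normal subgroup $U \le \hGam$ with $U \cap C = C_1$ and an infinite set $P$ of odd places outside $S \cup \mathcal{A}$ with the following property. For every $v \in P$ and $\eps > 0$, there is $j \ge 1$ such that the compact set
\[ Z_v(j) = \left\{ x \in U : \begin{array}{l} x_v \in \Omega_v(j), \text{ and } x \text{ commutes with some} \\ u \in \hGam \text{ with } u_v \not\equiv \pm 1 \bmod \fp_v \end{array} \right\} \]
has relative Haar measure at most $\eps$ in every coset of $C_1$.
\end{proposition}

\begin{proof}
Choose an open normal subgroup $N \le C_1$ such that $\Phi = C_1/N$ is simple, and an open normal subgroup $O \le \hGam$ with $O \cap C \subseteq N$. Put $U = OC_1$. Then $U \cap C = C_1$, and $C_1 \to \Phi$ extends to a homomorphism $\rho \colon U \to \Phi$ that is trivial on $O$. For $g \in \hG$ we define
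\[ \rho_g \colon gUg^{-1} \longrightarrow \Phi, \qquad \rho_g(x) = \rho(g^{-1}xg). \]
Let $P$ consist of the odd places outside $\mathcal{A}$ provided by Lemma~\ref{lem:places}, and fix $v \in P$. Put $\Lambda = \pi^{-1}(\G(k_v))$ and $A = \Lambda\hGam$.

\medskip
\emph{Step 1. Let $\sigma \in \hGam$ with $\sigma_v \ne \pm 1$ and let $r \ge 1$. There are $g_1, \dots, g_r \in A$ such that, for all $a_i, b_i \in \Phi$, the set
\[ \{ c \in C_1 : a_i\,\rho_{g_i}(c) \text{ is conjugate to } b_i\,\rho_{\sigma g_i}(c) \text{ for } i = 1, \dots, r \} \]
has measure at most $2^{-r}$ in $C_1$.}

If $\Phi = \mathbb{F}_\ell$ is abelian, let $\mathcal{M}$ be the $\mathbb{F}_\ell$-span of the characters $\rho_g|_{C_1}$ with $g \in A$. Otherwise put $\ell = 2$ and let $\mathcal{M}$ be the $\mathbb{F}_2$-vector space whose basis is the set of $A$-conjugates of $N$. In both cases $A$ acts linearly on $\mathcal{M}$, and the elements $a$ for which $(a-1)\mathcal{M}$ is finite form a normal subgroup $A_f$.

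Suppose that $\sigma \in A_f$. Then $A_f \cap \Lambda$ contains $[\sigma,\Lambda]$, so its image is a noncentral normal subgroup of $\SL_2(k_v)$, hence the whole group. Choose $a \in A_f \cap \Lambda$ such that $\pi(a)$ has infinite order. Some power $a^e$ with $e \ge 1$ acts trivially on $(a-1)\mathcal{M}$. Then $(a^e-1)^2 = 0$, so $a^{e\ell}$ acts trivially on $\mathcal{M}$. Therefore the kernel of the action of $\Lambda$ also maps onto $\SL_2(k_v)$. This kernel normalizes $N$, contrary to $v \in P$.

So $(\sigma-1)\mathcal{M}$ is infinite. In the abelian case, we can choose the $g_i$ so that the characters $\rho_{\sigma g_i} - \rho_{g_i}$ of $C_1$ are linearly independent. The set in question then has measure $\ell^{-r}$. In the nonabelian case, $\sigma$ moves infinitely many basis elements, and we can choose the $g_i$ so that the $2r$ maps $\rho_{g_i}, \rho_{\sigma g_i}$ have distinct kernels on $C_1$. Together they map $C_1$ onto $\Phi^{2r}$. A conjugacy class contains at most half of $\Phi$, and the bound follows.

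\medskip
\emph{Step 2. The choice of $j$.} The group $U' = \{x \in U : x_v = 1\}$ contains $C_1$ and is normal in $\hGam$. For $x \in U'$, the map $g \mapsto [x,g]C_1$ is a homomorphism from $\Lambda/C = \SL_2(k_v)$ to the abelian group $C/C_1$, hence trivial. Thus $U'$ is normal in $A$. Note also that $\hGam/U' \to K_v$ has finite kernel.

Let $T$ be the centralizer of $w$ in $K_v$. It is the direct product of its first congruence subgroup and a finite group $T'$ of order $q_v \pm 1$. Let $\Theta \subset \hGam$ be a set of representatives modulo $U'$ of the elements whose $v$-component lies in $T' \setminus \{\pm 1\}$. This set is finite. Choose $r$ with $|\Theta| 2^{-r} \le \eps$, and apply Step~1 to each $\sigma \in \Theta$. Let $W$ be the intersection of $U$ with all the resulting groups $g_iUg_i^{-1}$ and $\sigma g_iU(\sigma g_i)^{-1}$. It is an open subgroup containing $U'$. By compactness, the following hold for large $j$:
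\begin{enumerate}
\item[(a)] if $x \in U$ and $x_v \equiv 1 \bmod \varpi^j$, then $x \in W$;
\item[(b)] if $u \in \hGam$ and $u_v$ is congruent modulo $\varpi^j$ to an element of $T' \setminus \{\pm 1\}$, then $u \in \Theta W$.
\end{enumerate}

\medskip
\emph{Step 3. The estimate.} Consider a coset $x_0C_1$ that meets $Z_v(j)$. Since $Z_v(j)$ is invariant under conjugation by $\hGam$, we may assume $(x_0)_v \in T$ by \eqref{eq:shape}. By (a), the coset lies in $W$. Let $x = x_0c \in Z_v(j)$ and let $u$ be as in the definition of $Z_v(j)$. Then $u_v \in T$, and its component in $T'$ is not $\pm 1$. After replacing $u$ by its $q_v^{2j}$-th power, (b) gives $u \in \sigma W$ for some $\sigma \in \Theta$. For the elements $g_i$ attached to $\sigma$, we get $ug_i \in \sigma g_iU$. Hence
\[ \rho_{g_i}(x) = \rho_{g_i}(u^{-1}xu) = \rho_{ug_i}(x) \]
is conjugate to $\rho_{\sigma g_i}(x)$ for all $i$. Step~1, with $a_i = \rho_{g_i}(x_0)$ and $b_i = \rho_{\sigma g_i}(x_0)$, confines $c$ to a set of measure at most $|\Theta|2^{-r}$.
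\end{proof}

\section{Selmer groups of Pell conics}\label{sec:sieve}

A \emph{box} is a set $B = \prod_v B_v \subset \A$, where each $B_v$ is a closed disc of positive radius in $k_v$ and $B_v = \OO_v$ for almost all $v$. We write $|B|$ for its volume, normalized so that $\A/k$ has volume one. Then
\begin{equation}\label{eq:count}
\#(k \cap B) = |B| + O\bigl(1 + |B|^{1-1/n}\bigr),
\end{equation}
with a constant depending only on $k$. Indeed, by the finiteness of the class number and the unit theorem, we can scale and translate $B$ by elements of $k$ so that its finite part comes from a fixed finite list of fractional ideals and its archimedean radii are comparable. Then \eqref{eq:count} is the usual count of lattice points in a convex body.

We shall use Mertens' estimates
\[ \sum_{\N\fp \le y} \frac{1}{\N\fp} = \log\log y + \mathrm{const} + o(1), \qquad \sum_{\N\fp \le y} \frac{\log \N\fp}{\N\fp} \ll \log y \]
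without further mention. The next lemma collects three standard bounds. Implied constants may always depend on $k$.

\begin{lemma}\label{lem:analytic}
Let $b, y \ge 1$.
\begin{enumerate}
\item If $g$ is a multiplicative function supported on squarefree ideals with $0 \le g(\fp) \le b/\N\fp$, then
\[ \sum_{\N\fm \le y} g(\fm) \gg_b \exp \sum_{\N\fp \le y} g(\fp). \]
\item Let $B$ be a box with $|B| \ge y$ and let $\mathcal{P}$ be a set of primes of norm at most $y$ at which $B_\fp = \OO_\fp$. For $\fp \in \mathcal{P}$, let $f_\fp \colon \OO_\fp/\fp \to [-b,b]$ have mean at most $b/\N\fp$. Then
\[ \sum_{t \in k \cap B} \exp \sum_{\fp \in \mathcal{P}} \frac{f_\fp(t)}{\N\fp} \ll_b |B|. \]
\item Let $\chi$ be a nontrivial quadratic Hecke character whose conductor has norm at most $Q$, where $Q \ge 3$. Then we have the upper bounds
\[ \sum_{Q < \N\fp \le y} \frac{\chi(\fp)}{\N\fp} \le O(1), \qquad L(1,\chi) \ll \exp \sum_{\N\fp \le Q} \frac{\chi(\fp)}{\N\fp}. \]
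\end{enumerate}
\end{lemma}

\begin{proof}
(1) Give weight $g(\fm)$ to each ideal composed of primes of norm at most $y^\theta$. The weighted mean of $\log \N\fm$ is $O(b\theta\log y)$. For small $\theta$ depending on $b$ and $k$, Markov's inequality puts at least half of the weight on $\N\fm \le y$. The total weight is $\prod_{\N\fp \le y^\theta}(1+g(\fp)) \gg_b \exp\sum_{\N\fp \le y} g(\fp)$.

(2) Put $h = \sum_{\fp \in \mathcal{P}} b/\N\fp$. Let $g_t(\fp) = (b + f_\fp(t))/\N\fp$ for $\fp \in \mathcal{P}$ and $g_t(\fp) = 0$ otherwise. By (1), the summand is $\ll_b e^{-h}\sum_{\N\fm \le y} g_t(\fm)$. By \eqref{eq:count}, each residue class modulo $\fm$ contains $O(|B|/\N\fm)$ elements of $k \cap B$. So the sum over $t$ is
\[ \ll_b |B|\, e^{-h} \prod_{\fp \in \mathcal{P}} \Bigl(1 + \frac{b}{\N\fp} + \frac{b}{\N\fp^2}\Bigr) \ll_b |B|. \]

(3) For $y \ge 3$, comparison with the Euler product gives
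\[ \log L(1 + 1/\log y, \chi) = \sum_{\N\fp \le y} \frac{\chi(\fp)}{\N\fp} + O(1). \]
For real $\xi \in (1,2]$, each nontrivial zero contributes a nonpositive real part to the Hadamard expansion of $-L'/L(\xi,\chi)$ \cite[Theorem~5.6]{IK}. Hence $-L'/L(\xi,\chi) \le O(\log Q)$. For $y \ge Q$, integrating from $1 + 1/\log y$ to $1 + 1/\log Q$ gives the first bound. Integrating from $1$ gives the second.
\end{proof}

Let $\Sigma$ be a finite set of places, containing the infinite and the dyadic ones, such that the ring $\OO_\Sigma$ of $\Sigma$-integers is principal. Fix $v_1 \in \Sigma$. Let $P_0$ be a set of $s$ places outside $\Sigma$ and put $\Sigma' = \Sigma \cup P_0$. We consider a family of boxes $B$ of the following form:
\begin{itemize}
\item $B_v = \OO_v$ for $v \notin \Sigma'$;
\item $B_v = B_v(j_v)$ for $v \in P_0$, with fixed $j_v \ge 1$;
\item $B_v$ is a fixed disc for $v \in \Sigma \setminus \{v_1\}$;
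\item $B_{v_1}$ is a disc about $0$ whose radius tends to infinity.
\end{itemize}
Put $X = |B|$. For $t \in k \cap B$ with $t \ne \pm 2$, let $\ft_\pm$ be the part of the ideal $(2 \pm t)$ prime to $\Sigma'$. These two ideals are coprime. The product formula gives $\N\ft_\pm \le cX$, with $c$ depending on the family. We call $t$ \emph{squarefree} if $t \ne \pm 2$ and $\ft_+\ft_-$ is squarefree. Let $\Sel(t)$ be the group of all $\delta \in k^\times/k^{\times 2}$ such that
\begin{enumerate}
\item[(S1)] $v(\delta)$ is even for all $v \notin \Sigma'$ not dividing $\ft_+\ft_-$;
\item[(S2)] the Hilbert symbol $(\delta, t^2-4)_v$ is trivial for all $v \notin \Sigma'$;
\item[(S3)] $\delta$ is a square in $k_v$ for all $v \in P_0$.
\end{enumerate}
It contains the classes of $2 \pm t$, which are the norms of $1 \pm x$ in the algebra $k[x]/(x^2 - tx + 1)$. We show that these two classes usually generate it.

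\begin{proposition}\label{prop:selmer}
For every $\eps > 0$ there is $s_0$, depending only on $k$, $\Sigma$ and $\eps$, such that every family as above with $s \ge s_0$ satisfies
\[ \limsup_{X \to \infty} \frac{1}{X}\, \#\{ t \in k \cap B : t \text{ is squarefree and } |\Sel(t)| > 4 \} \le \eps. \]
\end{proposition}

\begin{proof}
Let $\eta > 0$ be small in terms of $k$, and put $\lambda = \log(1/\eta)$ and $z = X^{\eta^2}$. Implied constants may depend on $k$ and $\Sigma$, and on $\eta$ only where indicated. We take $X$ large in terms of $\eta$ and the family. The \emph{$y$-smooth part} of an ideal is its largest divisor composed of primes of norm at most $y$. We write $\omega(\fm)$ for the number of prime divisors of $\fm$.

\medskip
\emph{Step 1. All but $O(X/\lambda)$ squarefree $t$ have these two properties:
\begin{enumerate}
\item[(A)] the $z$-smooth part of $\ft_+\ft_-$ has norm at most $X^{\eta/4}$;
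\item[(B)] whenever $\ft_+ = \fa\fa'$, one factor has norm at most $X^{1/2-\eta}$.
\end{enumerate}}

For $0 < \theta \le 1$, \eqref{eq:count} gives
\[ \sum_t \sum_{\fp \mid \ft_+\ft_-,\ \N\fp \le X^\theta} \log \N\fp \ll \theta X \log X. \]
Taking $\theta = \eta^2$, we see that (A) fails for $O(\eta X)$ squarefree $t$. For (B) we follow Erd\H{o}s's argument on divisors in short intervals, cf.\ \cite[Chapter~2]{HT}. Taking $\theta = \eta$ and discarding $O(X/\lambda)$ elements, we may assume that the $X^\eta$-smooth part of $\ft_+$ has norm at most $X^{\lambda\eta}$. By \eqref{eq:count}, the number of $\fp \mid \ft_+$ with $X^\eta < \N\fp \le X^{1/3}$ has mean and variance $\lambda + O(1)$ as $t$ ranges over $k \cap B$. There are at most three larger prime divisors. By Chebyshev's inequality, after discarding another $O(X/\lambda)$ elements, $\ft_+$ has at most $1.1\lambda$ prime divisors of norm above $X^\eta$.

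Suppose that $\ft_+ = \fa\fa'$ violates (B). Both factors then have norm between $X^{1/2-\eta}$ and $cX^{1/2+\eta}$. Removing the $X^\eta$-smooth part from a suitable one of them, we obtain a divisor $\fe$ of $\ft_+$ with no prime factor of norm at most $X^\eta$ and with
\[ \omega(\fe) \le 0.55\lambda, \qquad X^{1/2 - 2\lambda\eta} \le \N\fe \le X^{1/2 + 2\lambda\eta}. \]
Write $\fe = \fp\fe'$ with $\fp$ of maximal norm, so that $\N\fp \ge X^{1/(2\lambda)}$. For given $\fe'$, the sum of $1/\N\fp$ over the possible $\fp$ is $O(\lambda^2\eta)$. Moreover,
\[ \sum_{\fe'} \frac{1}{\N\fe'} \le 2^{0.55\lambda} \prod_{X^\eta < \N\fp \le X} \Bigl(1 + \frac{1}{2\N\fp}\Bigr) \ll e^{0.9\lambda} = \eta^{-0.9}. \]
Each $\fe$ divides $\ft_+$ for $O(X/\N\fe)$ values of $t$. So the number of remaining $t$ that violate (B) is $O(\lambda^2\eta^{0.1}X) = O(X/\lambda)$.

\medskip
\emph{Step 2. Choice of a small Selmer class.} Let $t$ be squarefree with (A), (B) and $|\Sel(t)| > 4$. Choose $\delta \in \Sel(t)$ outside the subgroup generated by $2+t$ and $2-t$. Let $\fc$ be the product of the primes outside $\Sigma$ at which $\delta$ has odd valuation. By (S1) and (S3), we have $\fc = \fa\fb$ with $\fa \mid \ft_+$ and $\fb \mid \ft_-$. Multiplying $\delta$ by $2+t$ replaces $\fa$ by $\ft_+/\fa$, and multiplying by $2-t$ replaces $\fb$ by $\ft_-/\fb$. We may therefore assume $\N\fa \le X^{1/2-\eta}$ and $\N\fb \le (cX)^{1/2}$. Let $\fd$ be the $z$-smooth part of $\fc$. By (A),
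\begin{equation}\label{eq:small}
\delta \ne 1, \qquad \delta \text{ satisfies (S3)}, \qquad \N(\fc\fd) \le X^{1-\eta/2}.
\end{equation}

\medskip
\emph{Step 3. The number of $t$ belonging to one class.} Fix $\delta$ with \eqref{eq:small} and a factorization $\fc = \fa\fb$. Let $\chi_\delta$ be the character of $k(\sqrt{\delta})/k$. Let $\mathcal{P}_\delta$ be the set of primes $\fp \notin \Sigma'$ with $\N\fp \le z$ and $\chi_\delta(\fp) = -1$. A squarefree $t$ that leads to these data is subject to three conditions.
\begin{itemize}
\item We have $t \equiv -2 \bmod \fa$ and $t \equiv 2 \bmod \fb$.
\item For $\fp \mid \fd$, (S2) says that $-\delta(t^2-4)$ is a square in $k_\fp$. As $t^2-4$ has valuation one, this leaves $(\N\fp-1)/2$ classes modulo $\fp^2$.
\item For $\fp \in \mathcal{P}_\delta$ we have $t \not\equiv \pm 2 \bmod \fp$. Otherwise $t^2-4$ would have valuation one and (S2) would fail.
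\end{itemize}
The first two conditions place $t$ in one of at most $2^{-\omega(\fd)}\N\fd$ boxes of volume $X' = X/\N(\fc\fd) \ge X^{\eta/2}$. In each of them we sift by the third condition. Let $\fm$ denote squarefree products of primes in $\mathcal{P}_\delta$. By \eqref{eq:count}, the number of $t$ in the box with $\fm \mid t^2-4$ is $2^{\omega(\fm)}X'/\N\fm + R_\fm$, where $R_\fm \ll 2^{\omega(\fm)}X'^{\,1-1/n}$. Selberg's upper bound sieve \cite[Section~6.5]{IK}, whose proof applies verbatim to ideals, bounds the number of surviving $t$ by
\[ X' \Bigl( \sum_{\N\fm \le z} \prod_{\fp \mid \fm} \frac{2}{\N\fp-2} \Bigr)^{-1} + \sum_{\N\fm_1, \N\fm_2 \le z} \bigl|R_{\operatorname{lcm}(\fm_1,\fm_2)}\bigr|. \]
By Lemma~\ref{lem:analytic}(1), the first term is $\ll X'\Pi(\delta)$, where
\[ \Pi(\delta) = \exp\Bigl(-\sum_{\fp \in \mathcal{P}_\delta} \frac{2}{\N\fp}\Bigr) \gg (\log X)^{-2}. \]
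The second term is $O(z^4X'^{\,1-1/n})$, which is smaller if $\eta < 1/(8n)$. There are $2^{\omega(\fc)}$ factorizations of $\fc$, and $\omega(\fc) \le \omega(\fd) + \eta^{-2}$. Altogether, the number of $t$ belonging to $\delta$ is
\begin{equation}\label{eq:oneclass}
\ll_\eta \frac{X}{\N\fc}\,\Pi(\delta).
\end{equation}

\medskip
\emph{Step 4. Summation over the classes.} Let $Y \le 2X$ be a power of two and consider the classes with \eqref{eq:small} and $Y/2 < \N\fc \le Y$. As $\OO_\Sigma$ is principal, each has a representative $\delta$ that generates $\fc\OO_\Sigma$. Multiplying by the square of a $\Sigma$-unit, we can arrange that $|\delta|_v \ll Y^{1/|\Sigma|}$ for the normalized absolute values at all $v \in \Sigma$. So the representatives lie in a box $B^Y$, independent of $P_0$, with $B^Y_v = \OO_v$ for $v \notin \Sigma$ and $Y \le |B^Y| \ll Y$.

For $\fp \notin \Sigma$, let $f_\fp$ be $-1$ on the nonsquares modulo $\fp$ and $1$ on the squares, including zero. Its mean is $1/\N\fp$. For $\N\fp \le z$, we have $f_\fp(\delta) = -1$ exactly if $\fp \in \mathcal{P}_\delta$. Hence
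\[ \Pi(\delta) \ll \frac{1}{\log z} \exp \sum_{\fp \notin \Sigma,\ \N\fp \le z} \frac{f_\fp(\delta)}{\N\fp} \ll_\eta \frac{1}{\log X} \exp \sum_{\fp \notin \Sigma,\ \N\fp \le Y} \frac{f_\fp(\delta)}{\N\fp}. \]
For $Y \ge z$, the second inequality is Mertens' estimate. For $Y < z$ it follows from Lemma~\ref{lem:analytic}(3), because $\chi_\delta$ is nontrivial, has conductor of norm $O(Y)$, and satisfies $\chi_\delta(\fp) = f_\fp(\delta)$ for $\N\fp > Y$.

By (S3), $\delta$ is a nonzero square modulo every prime in $P_0$. At most $(2^{-s} + \kappa_Y)|B^Y|$ elements of $k \cap B^Y$ have this property, where $\kappa_Y \ge 0$ tends to zero as $Y \to \infty$ for fixed $P_0$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:analytic}(2), applied to the functions $2f_\fp$, show that the sum of \eqref{eq:oneclass} over our classes is
\[ \ll_\eta \frac{X}{\log X}\,(2^{-s} + \kappa_Y)^{1/2}. \]
There are $O(\log X)$ values of $Y$. Together with Step~1, the upper limit in the proposition is therefore $O(1/\lambda) + O_\eta(2^{-s/2})$. We choose first $\eta$ and then $s_0$.
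\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Assume for a contradiction that $C_1 \ne 1$. Let $U$ and $P$ be as in Proposition~\ref{prop:centralizer} and put $m = [C : C_1]$. We begin by describing how to choose a random element of $\Gamma$.

Choose $\Sigma \supseteq S \cup \mathcal{A}$ as in Section~\ref{sec:sieve} and so large that $\pi(U)$ contains $\prod_{v \notin \Sigma} K_v$. For $v \in \Sigma \setminus S$, choose a nonempty compact open set $\Omega_v \subseteq K_v \cap \pi(U)$ such that each $x \in \Omega_v$ has reduced trace $\tr x \ne \pm 2$ and $\mathcal{D}_v$ contains the maximal order of $k_v[x]$. For $v \in \mathcal{A}$ the last condition is automatic. For $v \notin \mathcal{A}$ it holds near any noncentral diagonal element of $K_v$, since nearby elements are $K_v$-conjugate to diagonal ones.

Let $v_1, v_2 \in S$ be distinct places at which $D$ splits. In $G_S = \prod_{v \in S}\G(k_v)$ we consider elements $a = (a_v)$ with
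\[ a_{v_1} = \operatorname{diag}(\alpha, \alpha^{-1}), \qquad |\alpha|_{v_1} \to \infty. \]
The other components are fixed and have trace $\ne \pm 2$, and $a_{v_2}$ is diagonal. Choose a compact identity neighborhood $\mathcal{V} = \prod_{v \in S}\mathcal{V}_v$ so small that the following hold for all $h \in \mathcal{V}^{-1}\mathcal{V}$: the upper left entry of $h_{v_1}$ is nonzero, and $\tr(a_vh_v)^2 - 4$ is nonzero for $v \ne v_1$ and a square for $v = v_2$. For large $\alpha$, the absolute value of $\tr(a_{v_1}h_{v_1})$ is comparable to that of $\alpha$. So $\tr(a_vh_v)^2-4$ is a nonzero square for $v = v_1$ as well.

Normalize the Haar measure of $G_S$ so that the lattice $\Gamma$ has covolume one. Let $\psi \ge 0$ be a product of smooth functions on the factors, with integral one and with support in the interior of $\mathcal{V}$. Put
\[ \phi(x) = \int_{G_S} \psi(xga^{-1})\,\psi(g)\,dg. \]
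This is the probability density of $g_1ag_2^{-1}$, where $g_1$ and $g_2$ are independent with density $\psi$. Note that $\tr(g_1ag_2^{-1}) = \tr(ah)$ with $h = g_2^{-1}g_1$. Let $\nu_\alpha$ be the measure on $\hGam$ that gives mass $\phi(x)$ to each $x \in \Gamma$. We write $\nu$ for the Haar probability measures of both $\hGam$ and $K$.

\begin{lemma}\label{lem:mixing}
Every open set $\mathcal{G} \subseteq \hGam$ satisfies $\liminf_\alpha \nu_\alpha(\mathcal{G}) \ge \nu(\mathcal{G})$.
\end{lemma}

\begin{proof}
Let $\Gamma' \le \Gamma$ be any normal subgroup of finite index. For $\gamma \in \Gamma$, the function $\Psi_\gamma(g) = \sum_{x \in \gamma\Gamma'}\psi(xg)$ on $\Gamma' \backslash G_S$ has integral one, and
\[ \sum_{x \in \gamma\Gamma'} \phi(x) = \int_{\Gamma' \backslash G_S} \Psi_\gamma(ga^{-1})\,\Psi_1(g)\,dg. \]
By strong approximation, $\Gamma$ is dense in $\prod_{v \in S \setminus \{v_1\}}\G(k_v)$. This group has no proper closed subgroup of finite index, so $\Gamma'$ is dense in it as well. Thus $\G(k_{v_1})$ acts ergodically on $\Gamma' \backslash G_S$. By the Howe--Moore theorem \cite{HM} it acts mixingly, so the integral tends to $[\Gamma:\Gamma']^{-1}$. Hence $\nu_\alpha$ converges to $\nu$ on all compact open sets, and these exhaust $\mathcal{G}$.
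\end{proof}

The data chosen so far remain fixed. Now let $P_0 \subset P \setminus \Sigma$ be a finite set with $\sum_{v \in P_0} 1/q_v \le 1$, and let $j_v \ge 1$ for $v \in P_0$. We put $\Sigma' = \Sigma \cup P_0$ and
\[ \Omega = \prod_{v \in \Sigma \setminus S} \Omega_v \times \prod_{v \in P_0} \Omega_v(j_v) \times \prod_{v \notin \Sigma'} K_v \ \subseteq\ \pi(U). \]
For $t \in k$, let
\[ r(t) = \sum_{x \in \Gamma \cap \Omega,\ \tr x = t} \phi(x). \]
This function is supported in a box $B$ of the form considered in Proposition~\ref{prop:selmer}. We can take the discs at the places in $\Sigma$ to be independent of $P_0$ and the $j_v$, with $\vol B_{v_1} \asymp |\alpha|_{v_1}$. As before, $X = |B|$. The next lemma says that the traces do not concentrate on a small part of the box.

\begin{lemma}\label{lem:traces}
There is a constant $c_1$, independent of $P_0$ and the $j_v$, such that $\sum_t r(t)^2 \le c_1\,\nu(\Omega)^2/X$ for all sufficiently large $\alpha$.
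\end{lemma}

\begin{proof}
All implied constants will be independent of $P_0$, $j_v$, $\alpha$ and $t$. Choose a product $\psi' \ge 0$ of smooth functions, supported in $\mathcal{V}$, with $\psi'(g^{-1}\,\cdot) \ge \psi$ for all $g$ near $1$. Define $\phi'$ from $\psi'$ as $\phi$ was defined from $\psi$. Then $\phi'(g^{-1}xg) \ge \phi(x)$ for these $g$. Let $F = \prod_v F_v$ be the product of $\phi'$ and the characteristic function of $\Omega$, and let $\G' = \mathbf{PGL}_1(D)$. For $v \notin \Sigma$, the function $F_v$ is invariant under conjugation by $\GL_2(\OO_v)$. Therefore
\[ r(t) \le \sum_{x \in \G(k),\ \tr x = t} F(g^{-1}xg) \]
for all $g$ in a fixed identity neighborhood of $\G'(\A)$.

Suppose $r(t) \ne 0$. Then $t \ne \pm 2$, and by the Skolem--Noether theorem the sum runs over a single $\G'(k)$-orbit. The stabilizer of a point $x$ is the torus $\mathbf{T}$ with $\mathbf{T}(k) = k(x)^\times/k^\times$. Let $\chi_t$ be the character of the quadratic field $k(x) = k(\sqrt{t^2-4})$. We integrate over $\G'(k) \backslash \G'(\A)$ and unfold, as in the adelic proof of Siegel's mass formula \cite{Weil}. The torus $\mathbf{T}$ has Tamagawa number $2$, and its Tamagawa measure is formed with the convergence factors $(1 - \chi_t(v)/q_v)^{-1}$ and the global factor $L(1,\chi_t)^{-1}$. This yields
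\begin{equation}\label{eq:siegel}
r(t) \ll L(1,\chi_t) \prod_{v \mid \infty} \beta_v(t) \prod_{v \nmid \infty} \Bigl(1 - \frac{\chi_t(v)}{q_v}\Bigr)\beta_v(t).
\end{equation}
Here $\beta_v(t)$ is the integral of $F_v$ over the surface $\{\operatorname{Nrd} = 1,\ \tr = t\}$ in $D_v$ against the invariant form $dx/(d\operatorname{Nrd} \wedge\, d\tr)$, where $dx$ comes from an $\OO_\Sigma$-basis of $\OO_\Sigma\mathcal{D}$. In other words, $\beta_v$ is the density of the image under $\tr$ of $F_v$ times a fixed Haar measure on $\G(k_v)$. It is continuous away from $\pm 2$. For $v \notin \Sigma$, this Haar measure gives $K_v$ the volume $1 - q_v^{-2}$. We estimate the local factors.

\begin{itemize}
\item For $v \in \Sigma \setminus \{v_1\}$, the function $F_v$ is fixed and $\tr$ is a submersion on its support. So $\beta_v \ll 1$.
\item At $v_1$, we need the density of $\alpha h_{11} + \alpha^{-1}(1 + h_{12}h_{21})/h_{11}$. Here $(h_{11}, h_{12}, h_{21})$ has a fixed bounded density with compact support in $\{h_{11} \ne 0\}$. As a function of $h_{11}$, the expression is at most two-to-one and its derivative is comparable to $\alpha$. So $\beta_{v_1} \ll |\alpha|_{v_1}^{-1}$.
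\item For $v \in P_0$, \eqref{eq:shape} shows that $\beta_v$ is constant on $B_v$. So $\beta_v = \vol \Omega_v(j_v)/\vol B_v$.
\item For $v \notin \Sigma'$, we have $\beta_v(t) = \gamma(t^2/4 - 1)$, where $\gamma$ is the density of the values of $x_1^2 + x_2x_3$ on $\OO_v^3$. Counting solutions modulo $\fp_v$ gives $\beta_v(t) = 1 + \chi_t(v)/q_v$ if $v \nmid t^2-4$. For nonzero $e \in \varpi\OO_v$, separating the primitive vectors gives $\gamma(e) = 1 - q_v^{-2} + q_v^{-1}\gamma(e/\varpi^2)$. By induction, $\beta_v \le 1 + 1/q_v$ in all cases.
\end{itemize}

Inserting these bounds in \eqref{eq:siegel} and using $\sum_{v \in P_0}1/q_v \le 1$, we get
\[ r(t) \ll \frac{\nu(\Omega)}{X}\, L(1,\chi_t) \prod_{\fp \mid \ft_+\ft_-} \Bigl(1 + \frac{1}{\N\fp}\Bigr)^2. \]
For large $\alpha$, both $\ft_+\ft_-$ and the conductor of $\chi_t$ have norm at most $X^3$. Let $f_\fp(t) = 3$ if $\fp \mid t^2-4$, and let $f_\fp(t)$ be the quadratic residue symbol of $t^2-4$ otherwise. Lemma~\ref{lem:analytic}(3) with $Q = X^3$ gives
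\[ r(t) \ll \frac{\nu(\Omega)}{X} \exp \sum_{\fp \notin \Sigma',\ \N\fp \le X} \frac{f_\fp(t)}{\N\fp}, \]
since the primes in $\Sigma'$ and those with $X < \N\fp \le X^3$ contribute a bounded factor. The mean of $f_\fp$ is $5/\N\fp$. So Lemma~\ref{lem:analytic}(2), applied to the functions $2f_\fp$, completes the proof.
\end{proof}

The higher rank assumption enters through the following lemma.

\begin{lemma}\label{lem:units}
Let $\alpha$ be large and let $x \in \Gamma \cap \Omega$ satisfy $\phi(x) > 0$. Suppose that $t = \tr x$ is squarefree, that $x \in U$, and that $x \notin Z_v(j_v)$ for all $v \in P_0$. Then $|\Sel(t)| \ge 8$.
\end{lemma}

\begin{proof}
Let $E$ be the group of elements of norm one in the quadratic extension $k(x)/k$ that are units at all places not above $S$. By the unit theorem, its rank is the number of places in $S$ that split in $k(x)$. These include $v_1$ and $v_2$. Since also $-1 \in E$, we have $|E/E^2| \ge 8$.

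For every $v \notin S$, the order $\mathcal{D}_v$ contains the maximal order of $k_v[x]$. For $v \in \Sigma'$ this follows from $x \in \Omega$. For $v \notin \Sigma'$, the order $\OO_v[x]$ is itself maximal, because its discriminant $t^2-4$ has valuation at most one. Hence $E \subseteq \Gamma$. As $E$ commutes with $x$ and $x \notin Z_v(j_v)$, every $u \in E$ is congruent to $1$ or $-1$ modulo $\fp_v$ for each $v \in P_0$.

By Hilbert's Theorem~90, we can write $u \in E$ as $y/\bar{y}$ with $y \in k(x)^\times$. Then $\delta(u) = y\bar{y}$ defines a homomorphism $E \to k^\times/k^{\times 2}$. If $y\bar{y} = b^2$ with $b \in k$, then $u = (y/b)^2$ and $y/b \in E$. So the kernel is $E^2$, and it remains to check that the image lies in $\Sel(t)$.

A place $v$ as in (S1) is unramified in $k(x)$. Since $y/\bar{y}$ is a unit above $v$, the element $y$ is a local unit times an element of $k_v^\times$, so $v(y\bar{y})$ is even. Condition (S2) holds because $\delta(u)$ is a norm from $k(x)$. Finally, let $v \in P_0$. If $u \equiv 1 \bmod \fp_v$, we take $y = 1+u$ and find that $\delta(u) = 2 + \tr u \equiv 4$ is a square in $k_v$. Taking $y = x - \bar{x}$ shows that $\delta(-1) = 4 - t^2$, which is a square in $k_v$ because $t \in B_v(j_v)$. This proves (S3).
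\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
We continue under the assumption $C_1 \ne 1$. Put $c_0 = \prod_{v \notin \Sigma}(1 - 3q_v^{-2}) > 0$ and choose $\eps > 0$ with
\begin{equation}\label{eq:eps}
(2c_1\eps)^{1/2} < \frac{c_0}{2m}.
\end{equation}
Let $s \ge 1$ be at least the number $s_0$ from Proposition~\ref{prop:selmer}. Since $P$ is infinite, we can choose $P_0 \subset P \setminus \Sigma$ with $s$ elements and $\sum_{v \in P_0} 1/q_v \le 1$. By Proposition~\ref{prop:centralizer}, we can then choose the $j_v$ so that each $Z_v(j_v)$ has relative measure at most $1/(2s)$ in every coset of $C_1$.

By \eqref{eq:count}, the number of $t \in k \cap B$ with $\fp^2 \mid \ft_+\ft_-$ for some prime of norm greater than $y$ is
\[ \ll \sum_{y < \N\fp \le (cX)^{1/2}} \Bigl(\frac{X}{\N\fp^2} + 1\Bigr). \]
Fix $y$ such that this number is at most $\eps X$ for large $X$. Let $\mathcal{E} \subset k \cap B$ consist of these $t$ together with the squarefree $t$ for which $|\Sel(t)| > 4$. Proposition~\ref{prop:selmer} gives $\limsup |\mathcal{E}|/X \le 2\eps$.

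Let $\Omega'$ be the set of $x \in \Omega$ such that $\tr(x_v)^2 - 4$ has valuation at most one for all $v \notin \Sigma'$ with $q_v \le y$. By the bound $\beta_v \le 1 + 1/q_v$, the condition at $v$ removes from $K_v$ a proportion of at most $2/(q_v(q_v-1)) \le 3q_v^{-2}$. So $\nu(\Omega') \ge c_0\nu(\Omega)$. Each fiber of $\pi$ over $\Omega'$ meets $U$ in exactly one of its $m$ cosets of $C_1$. Therefore the open set
\[ \mathcal{G} = \bigl(U \cap \pi^{-1}(\Omega')\bigr) \setminus \bigcup_{v \in P_0} Z_v(j_v) \]
has measure at least $c_0\nu(\Omega)/(2m)$.

Let $x \in \Gamma \cap \mathcal{G}$ with $\phi(x) > 0$. Then $\tr x \in \mathcal{E}$: if the trace is squarefree, this is Lemma~\ref{lem:units}, and otherwise it follows from $x \in \Omega'$. Lemmas~\ref{lem:mixing} and~\ref{lem:traces} and the Cauchy--Schwarz inequality now give
\[ \frac{c_0}{2m}\,\nu(\Omega) \le \liminf_\alpha \nu_\alpha(\mathcal{G}) \le \limsup_\alpha \sum_{t \in \mathcal{E}} r(t) \le (2c_1\eps)^{1/2}\,\nu(\Omega). \]
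This contradicts \eqref{eq:eps}. Hence $C_1 = 1$, so $C$ is central. Parts (1) and (2) of Theorem~\ref{thm:known} identify it.
\end{proof}

From here on, $\Gamma$ and $\Delta$ again denote the lattices of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:real}]
By Margulis' arithmeticity theorem \cite[Chapter~IX]{Margulis}, each of the two lattices is arithmetic in a simply-connected group of type $A_1$ over a number field. Such a group is $\mathbf{SL}_1(D)$ for a quaternion algebra $D$, which here splits at $a+b \ge 2$ infinite places. By Theorem~\ref{thm:csp}, the congruence kernel is finite of the same order as the metaplectic kernel. So both lattices have CSP*, and Theorem~\ref{thm:kkk}(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By arithmeticity, $\Gamma$ is commensurable with an $S$-arithmetic group as in Theorem~\ref{thm:csp}, so it has CSP*. In particular, $\hGam$ and $\prod_{v \notin S}K_v$ have isomorphic open subgroups. Up to finitely many isomorphism types, the nonabelian composition factors of finite quotients of $\Gamma$ are therefore groups $\operatorname{PSL}_2(\mathbb{F}_q)$. These have abelian Sylow $p$-subgroups for all odd $p$.

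Likewise, $\Delta$ is commensurable with a $T$-arithmetic subgroup of a simply-connected absolutely almost simple group $\mathbf{H}$. By strong approximation, finite simple groups of the same absolute Lie type as $\mathbf{H}$, in arbitrarily large characteristic $p$, occur as composition factors of finite quotients of $\Delta$. Their Sylow $p$-subgroups are nonabelian unless the type is $A_1$. Since $\hGam \cong \widehat{\Delta}$, the group $\mathbf{H}$ has type $A_1$. Thus $\Delta$ also has CSP* by Theorem~\ref{thm:csp}, and Theorem~\ref{thm:kkk}(2) finishes the proof.
\end{proof}

\begin{example}
The lattices in Theorem~\ref{thm:real} need not be isomorphic. The field $k = \mathbb{Q}[x]/(x^4-x-1)$ has two real places $w_1, w_2$, one complex place, and no nontrivial automorphism. Fix a finite place $v_0$ and let $D_i$ be the quaternion algebra ramified exactly at $v_0$ and $w_i$. The norm one groups $\Gamma_i$ of maximal orders in $D_i$ are uniform irreducible lattices in $\SL_2(\mathbb{R}) \times \SL_2(\mathbb{C})$. Their congruence kernels are trivial by Theorem~\ref{thm:csp}, and the orders are isomorphic at every finite place. Hence $\widehat{\Gamma_1} \cong \widehat{\Gamma_2}$. By superrigidity, an isomorphism between finite index subgroups of $\Gamma_1$ and $\Gamma_2$ would induce an automorphism of $k$ taking $w_1$ to $w_2$. So the two lattices are not even abstractly commensurable.
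\end{example}

\begin{thebibliography}{99}

\bibitem{EM} A.~Eskin and C.~McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. \textbf{71} (1993), 181--209.

\bibitem{FK} \'E.~Fouvry and J.~Kl\"uners, \emph{On the 4-rank of class groups of quadratic number fields}, Invent. Math. \textbf{167} (2007), 455--513.

\bibitem{HT} R.~R.~Hall and G.~Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.

\bibitem{HB} D.~R.~Heath-Brown, \emph{The size of Selmer groups for the congruent number problem}, Invent. Math. \textbf{111} (1993), 171--195.

\bibitem{HM} R.~Howe and C.~C.~Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979), 72--96.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem{KKK} H.~Kammeyer, S.~Kionke and R.~K\"ohl, \emph{Profiniteness of higher rank volume}, arXiv:2412.13056.

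\bibitem{Lem} F.~Lemmermeyer, \emph{Higher descent on Pell conics I. From Legendre to Selmer}, arXiv:math/0311309.

\bibitem{Margulis} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{OpenAI} OpenAI, \emph{The Margulis--Platonov conjecture over number fields}, preprint (2026), github.com/openai/math.

\bibitem{PlRa} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{PS} B.~Poonen and M.~Stoll, \emph{Most odd degree hyperelliptic curves have only one rational point}, Ann. of Math. \textbf{180} (2014), 1137--1166.

\bibitem{PR96} G.~Prasad and A.~S.~Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES \textbf{84} (1996), 91--187.

\bibitem{PRsurvey} G.~Prasad and A.~S.~Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, in: Collected papers of John Milnor V, American Mathematical Society, 2010.

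\bibitem{PR16} G.~Prasad and A.~S.~Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. \textbf{292} (2016); arXiv:1503.03713.

\bibitem{RR} M.~M.~Radhika and M.~S.~Raghunathan, \emph{On the congruence subgroup problem for anisotropic groups of inner type $A_n$}, Math. Z. \textbf{295} (2020).

\bibitem{Rap} A.~S.~Rapinchuk, \emph{The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density}, arXiv:2603.27472.

\bibitem{Reid} A.~W.~Reid, \emph{Profinite rigidity}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro 2018, Vol.~II.

\bibitem{Serre} J.-P.~Serre, \emph{Le probl\`eme des groupes de congruence pour $\mathrm{SL}_2$}, Ann. of Math. \textbf{92} (1970), 489--527.

\bibitem{Serre90} J.-P.~Serre, \emph{Sp\'ecialisation des \'el\'ements de $\mathrm{Br}_2(\mathbf{Q}(T_1,\dots,T_n))$}, C. R. Acad. Sci. Paris \textbf{311} (1990), 397--402.

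\bibitem{Weil} A.~Weil, \emph{Adeles and algebraic groups}, Birkh\"auser, 1982.

\bibitem{Xu} X.~Xu, \emph{Profinite rigidity in lattices of $\mathrm{PSL}(2,\mathbb{C})$}, arXiv:2608.07350.

\end{thebibliography}

\end{document}
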